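# Sums of squares and connected real varieties that are not stably rational

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a positive definite real form of degree divisible by $4$, with smooth zero locus in $\mathbb P^m$, and let $N=2^r+1\ge 3$. For $N\ge m+2$, we prove that the quadric fibration $z_1^2+\dots+z_N^2=f$ is stably rational over $\mathbb R$ if and only if $f$ is a sum of $N$ squares of rational functions. For $N=m+1$, ternary quartics excepted, the very general such fibration is not stably rational. In particular, rationality is not a deformation invariant of geometrically rational real fourfolds. We also find real Gushel–Mukai fourfolds, and real intersections of a quadric and a cubic of unbounded dimension, that have connected real locus and are not stably rational.

**Résumé.** On relie la rationalité stable sur $\mathbb R$ des fibrations $z_1^2+\dots+z_N^2=f$ au dix-septième problème de Hilbert. On en déduit que la rationalité n'est pas invariante par déformation pour les variétés réelles géométriquement rationnelles de dimension $4$. On traite aussi deux familles de variétés de Fano.

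## Introduction

A smooth projective variety that is stably rational over $\mathbb R$ has connected real locus. Colliot-Thélène, Pirutka and Scavia [CPS] showed that, over the field of real Puiseux series, the converse fails in several simple classes of varieties, including quadric fibrations. They asked for examples over $\mathbb R$. Their proof specializes along a valuation of the ground field with real residue field, and $\mathbb R$ has no nontrivial valuation of this kind.

This article gives an obstruction that works over $\mathbb R$ itself. For one class of quadric fibrations it yields a necessary and sufficient condition.

Let $f\in\mathbb R[x_0,\dots,x_m]$ be a positive definite form of positive degree divisible by $4$, with smooth zero locus. Let $N=2^r+1$ with $r\ge1$, and let $X_f\to\mathbb P^m_{\mathbb R}$ be the projective quadric fibration
$$z_1^2+\dots+z_N^2=fw^2 .$$
The variety $X_f$ is smooth and geometrically rational, all its fibres are geometrically integral, and $X_f(\mathbb R)\simeq S^{N-1}\times\mathbb P^m(\mathbb R)$. We say that $f$ is *a sum of $N$ squares* if $f/x_0^{\deg f}$ is one in $\mathbb R(\mathbb P^m)$.

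**Theorem A** (Theorem 2.6). *If $N\ge m+2$, the following are equivalent: $X_f$ is rational; $X_f$ is stably rational; $X_f$ is $CH_0$-trivial; $f$ is a sum of $N$ squares.*

**Theorem B** (Theorem 3.3). *Let $N=m+1$ and $(m,\deg f)\neq(2,4)$. Then $X_f$ is not $CH_0$-trivial if the coefficients of $f$ are algebraically independent over $\mathbb Q$. The same holds for a dense set of forms $f$ with rational coefficients.*

The first case of Theorem B is a real counterpart of the theorem of Hassett, Pirutka and Tschinkel [HPT], in which every fibre is rational over $\mathbb C$.

**Corollary C** (Corollary 3.4, Proposition 5.1). *Fix $k\ge2$. The fourfolds $x^2+y^2+z^2=f$, with $f$ a smooth positive ternary form of degree $4k$, form a smooth projective family over a connected real base. The rational members are dense, and so are the members that are not stably rational. The unramified cohomology with $\mathbb Z/2$ coefficients of every member comes from $\mathbb R$.*

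The same starting point gives smooth Fano varieties of Picard rank one, defined over $\mathbb Q$, that have connected real locus and are not $CH_0$-trivial over $\mathbb R$ (Theorem 4.5). They occur among

1. Gushel–Mukai fourfolds;
2. intersections of a quadric and a cubic of dimension $2^k$, for every $k\ge2$.

The closest earlier results are the following.

1. Benoist and Wittenberg [BW1] found irrational real threefolds that are geometrically rational and have connected real locus. They use intermediate Jacobians and do not address stable rationality.
2. Colliot-Thélène and Pirutka [CP24] studied the threefolds $x^2+y^2+z^2=up(u)$. Benoist and Pirutka [BP] showed that some of them are not stably rational over the Puiseux field. The stably irrational examples over $\mathbb R$ in [CP24] are detected by the Brauer group and have geometrically reducible fibres.
3. Colliot-Thélène [CT] deduced from the Noether–Lefschetz theorem that a very general positive ternary form of degree at least $6$ is not a sum of three squares. Benoist [Be] proved that sums of three squares are nevertheless dense. We use the first idea and the second result.
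4. Over $\mathbb C$, stable irrationality is known for very general cubic threefolds [EGS], hypersurfaces of degree at least $4$ [BBPZ], and fourfolds of type $(2,3)$ [NO]. Very general Gushel–Mukai fourfolds are irrational [BMP]. To my knowledge, their stable rationality over $\mathbb C$ is open, as is that of intersections of type $(2,3)$ of large dimension.

The method uses no degeneration. From a decomposition of the diagonal we keep only the components whose function field cannot be ordered. They form a correspondence $W$ that fixes, modulo $2$, every line bundle that is trivial on the real locus (§1). On $X_f$ we compute one intersection number attached to $W$ in two ways. Rost's degree formula shows that it is odd unless $f$ is a sum of $N$ squares. The topology of the real locus shows that it is even (§§2–3). In §4 we use $W$ to split the equivariant cohomology of a Fano variety, and in §5 we compute unramified cohomology.

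The method needs a line bundle that is nonzero modulo $2$ and trivial on the real locus. A smooth cubic hypersurface of dimension at least $3$ has none, so the question of [CPS] for cubics of dimension at least $4$ is not answered here. Intersections of two quadrics are not treated.

### Notation and background

A smooth projective geometrically integral variety $X$ of dimension $n$ is *$CH_0$-trivial* if $\deg\colon CH_0(X_F)\to\mathbb Z$ is bijective for every field extension $F$. Equivalently,
$$\Delta_X=X\times z+Z\quad\text{in } CH_n(X\times X),\tag{0.1}$$
where $z$ is a zero-cycle of degree $1$ and no component of $Z$ dominates the first factor. Stably rational and retract rational varieties are $CH_0$-trivial [CP16, §1]. A correspondence $W$ acts by $W(\alpha)=p_{1*}(W\cdot p_2^*\alpha)$, and $W^t$ is its transpose.

Let $G=\operatorname{Gal}(\mathbb C/\mathbb R)=\{1,\sigma\}$. For a smooth real variety $V$, put
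$$H^i(V)=H^i(V(\mathbb C),\mathbb Z/2),\qquad H^i_G(V)=H^i_G(V(\mathbb C),\mathbb Z/2).$$
Then $H^*_G(V)$ is a module over $H^*(G,\mathbb Z/2)=\mathbb Z/2[\omega]$. We call a class *$\omega$-torsion* if a power of $\omega$ kills it. We use the following standard facts; see [BW2, §1].

- **(E1)** There are cycle classes $CH^c(V)\to H_G^{2c}(V)$, pull-backs and $\omega$-linear Gysin maps, with the usual compatibilities. There is a long exact sequence
$$H^{i-1}_G(V)\xrightarrow{\ \omega\ }H^i_G(V)\to H^i(V)\to H^i_G(V)\xrightarrow{\ \omega\ }H^{i+1}_G(V).$$
- **(E2)** The restriction $H^*_G(V)\to H^*(V(\mathbb R),\mathbb Z/2)[\omega]$ is bijective in degrees greater than $2\dim V$. Hence a class is $\omega$-torsion if and only if it restricts to zero on $V(\mathbb R)$.
- **(E3)** If $V$ is projective and geometrically connected of dimension $d$, and $V(\mathbb R)=\emptyset$, then $H_G^{2d}(V)\to H^{2d}(V)$ is zero. Indeed it is the pull-back along the double cover $V(\mathbb C)\to V(\mathbb C)/G$.

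## 1. A correspondence without real points

We say that a line bundle $L$ on a real variety $X$ is *trivial on $X(\mathbb R)$* if the topological real line bundle $L(\mathbb R)\to X(\mathbb R)$ is trivial.

**Proposition 1.1.** *Let $X$ be a $CH_0$-trivial smooth projective real variety of dimension $n$. There are integers $n_j$, smooth projective real varieties $Z_j$ of dimension $n$, and morphisms $p_j,q_j\colon Z_j\to X$, with the following properties.*

*(a) Each $Z_j(\mathbb R)$ is empty, and no $p_j$ is dominant.*

*(b) The correspondence $W=\sum n_j(p_j,q_j)_*[Z_j]$ satisfies $W(L)=L$ in $\operatorname{Pic}(X)/2$ for every $L$ that is trivial on $X(\mathbb R)$.*

*(c) The images of $W$ and $W^t$ in $H_G^*(X)$ consist of $\omega$-torsion classes.*

*Proof.* Resolve the singularities of the components of $Z$ in (0.1). This gives $Z=\sum n_j(p_j,q_j)_*[Z_j]$, with each $Z_j$ smooth, projective and integral. Let $W$ be the sum of the terms with $Z_j(\mathbb R)=\emptyset$. Then (a) holds, and (c) follows from (E1) and (E2).

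The cycle $X\times z$ acts by zero on $\operatorname{Pic}(X)$. To prove (b), it therefore suffices to show that $p_{j*}q_j^*L$ is divisible by $2$ whenever $Z_j(\mathbb R)\neq\emptyset$. This class vanishes unless $D_j=p_j(Z_j)$ is a divisor. In that case it equals $\delta[D_j]$, where $\delta$ is the degree of $q_j^*L$ on the generic fibre of $Z_j\to D_j$.

The set $Z_j(\mathbb R)$ is Zariski dense in $Z_j$. By generic smoothness, $\delta$ is thus the degree of $q_j^*L$ on a smooth real fibre $\Gamma$. This bundle is trivial on $\Gamma(\mathbb R)$, so a rational section has an even number of real zeros and poles, counted with multiplicity. Hence $\delta$ is even. ∎

## 2. Quadric fibrations over projective space

### 2.1. The varieties

**Situation 2.1.** Let $B=\mathbb P^m_{\mathbb R}$ with $m\ge 1$, and let $K=\mathbb R(B)$. Let $f$ be a positive definite form of degree $2e$, with $e>0$ even, whose zero locus $D\subset B$ is smooth. Let $N=2^r+1$ with $r\ge1$. In the bundle of lines of $\mathcal O(e)^N\oplus\mathcal O$, let $X=X_f$ be defined by $\sum z_i^2=fw^2$. It is smooth of dimension $n=m+N-1$. Write $\pi\colon X\to B$ for the projection.

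Let $Q\subset\mathbb P^{N-1}_{\mathbb R}$ be the anisotropic quadric $\sum z_i^2=0$, of dimension $d=2^r-1$. The divisor $E=\{w=0\}$ is isomorphic to $Q\times B$, and its normal bundle is
$$\mathcal N_E=\mathcal O_Q(1)\boxtimes\mathcal O_B(-e).\tag{2.1}$$
Let $i\colon E\to X$ be the inclusion and let $V=X\setminus E$. Fix $x\in Q(\mathbb C)$ and put
$$s=[\{x\}\times B]\in CH_m(X_{\mathbb C}),\qquad \varphi=\pi^*c_1(\mathcal O(1))^m\in CH^m(X).$$
Thus $s$ is a complex section and $\varphi$ is the class of a fibre.

The section $s$ shows that $X_{\mathbb C}$ is rational. As $e$ is even, the positive square root of $f$ trivializes $\mathcal O(e)$ on $B(\mathbb R)$. Hence
$$X(\mathbb R)=V(\mathbb R)\simeq S^{N-1}\times B(\mathbb R).\tag{2.2}$$
As $E(\mathbb R)=\emptyset$, the bundle $\mathcal O(E)$ is trivial on $X(\mathbb R)$.

### 2.2. The degree formula

We use Rost's degree formula in the form given by Merkurjev [Me]. For varieties $Y$ over a field $F$ of characteristic zero, there are additive Steenrod operations
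$$Sq_d\colon CH_d(Y)/2\to CH_0(Y)/2 .$$
They commute with proper push-forward. If $Y$ is smooth of dimension $d$, then $Sq_d[Y]=c_d(-T_Y)$; see [Br] or [EKM, Chapter XI].

Suppose that $Y$ is projective and all its closed points have even degree. Then the degree of an element of $CH_0(Y)/2$ is defined modulo $4$. We obtain a homomorphism
$$\eta=\tfrac12\deg\circ\, Sq_d\colon CH_d(Y)/2\to\mathbb Z/2,$$
which commutes with push-forward between such varieties.

By Springer's theorem this applies to an anisotropic quadric $Y$ of dimension $d$. If $h$ is its hyperplane class, then $c(-T_Y)=(1+2h)(1+h)^{-d-2}$ and $\deg h^d=2$. Therefore
$$\eta([Y])=\binom{2d+1}{d}=1\in\mathbb Z/2\qquad\text{when } d+1\text{ is a power of }2.\tag{2.3}$$

**Proposition 2.2.** *In Situation 2.1, assume that $f$ is not a sum of $N$ squares. Let $W\in CH_n(X\times X)$ satisfy $W(E)=E$ in $\operatorname{Pic}(X)/2$. Then $\deg(W(s)\cdot\varphi)$ is odd.*

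*Proof.* Embed $E$ in $X\times Q$ by $i$ and the projection to $Q$. Applying $W\times\mathrm{id}_Q$ to its class gives a cycle $\Theta\in CH_{d+m}(X\times Q)$. The push-forward of $\Theta$ to $X$ is $W(E)$. Its restriction to $X_{\mathbb C}\times\{x\}$ is $W(s)$. Hence its push-forward to $B\times Q$ is $\delta[B\times Q]$, where $\delta=\deg(W(s)\cdot\varphi)$.

Let $X_K$ be the generic fibre of $\pi$. Restrict $\Theta$ over the generic point of $B$ to get $\theta\in CH_d(X_K\times_KQ_K)$. Modulo $2$, its two push-forwards are
$$[Q_K]\in CH_d(X_K)/2,\qquad \delta[Q_K]\in CH_d(Q_K)/2 .$$
The quadric $Q_K$ is anisotropic because $K$ can be ordered. The quadric $X_K$ is then anisotropic by the assumption on $f$. So $\eta$ is defined on both quadrics and on their product. By (2.3), the first push-forward gives $\eta(\theta)=1$ and the second gives $\eta(\theta)=\delta$. ∎

### 2.3. Cycles of codimension $m$

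For a coefficient ring $\Lambda$, let $C_\Lambda$ be the cone of
$$\pi^*\colon R\Gamma(B(\mathbb C),\Lambda)\to R\Gamma(V(\mathbb C),\Lambda).$$
Let $S\to B$ be the double cover $y^2=f$. Let $\mathcal L$ be its sign local system, of rank one over $\mathbb Z$, on $(B\setminus D)(\mathbb C)$.

**Lemma 2.3.** *One has $H^j(C_\Lambda)=H_c^{j-N+1}((B\setminus D)(\mathbb C),\mathcal L\otimes\Lambda)$. This group vanishes for $j<n$, and $H^n(C_{\mathbb Z})$ is torsion free.*

*Proof.* The morphism $X\to B$ is proper and is smooth along $E$, and $E\to B$ is smooth. By proper base change and the Gysin sequence, the stalks of $R(\pi|_V)_*\Lambda$ are the cohomology of the fibres of $V$.

Over a point of $D$, the fibre is an affine cone and is contractible. Over any other point, it retracts onto the sphere $\sqrt f\cdot S^{N-1}$. Changing the sign of $\sqrt f$ reverses the orientation of this sphere, because $N$ is odd. So $R^0(\pi|_V)_*\Lambda=\Lambda$, the sheaf $R^{N-1}(\pi|_V)_*\Lambda$ is the extension by zero of $\mathcal L\otimes\Lambda$, and the other direct images vanish. This proves the formula.

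The variety $B\setminus D$ is smooth and affine of dimension $m$. Its compactly supported cohomology with values in any local system thus vanishes in degrees less than $m$. Applying this with $\Lambda=\mathbb Z/p$ for all primes $p$ gives the last assertion. ∎

Consider the following condition.

**(H)** *For every $\kappa\in CH^m(X)$, the class of $\kappa$ in $H^{2m}_G(V)$ lies in $\pi^*H_G^{2m}(B)$.*

**Lemma 2.4.** *Condition (H) holds if $N\ge m+2$. It also holds if $N=m+1$ and every element of $CH^m(X)$ has zero image in $H^{2m}(C_{\mathbb Q})$.*

*Proof.* In both cases $2m\le n$. By Lemma 2.3, the image of $\kappa$ in $H^{2m}(C_{\mathbb Z})$ vanishes, and so does its image in $H^{2m}(C_{\mathbb Z/2})$. The complex of $G$-modules $C_{\mathbb Z/2}$ has no cohomology below degree $2m$. Hence $H^{2m}(G,C_{\mathbb Z/2})$ injects into $H^{2m}(C_{\mathbb Z/2})$. We conclude with the exact sequence
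$$H^{2m}_G(B)\to H^{2m}_G(V)\to H^{2m}(G,C_{\mathbb Z/2}).\qquad ∎$$

### 2.4. The criterion

**Proposition 2.5.** *In Situation 2.1, assume (H). If $X$ is $CH_0$-trivial, then $f$ is a sum of $N$ squares.*

*Proof.* Take $W$ as in Proposition 1.1. Then $W(E)=E$ modulo $2$. Put $\kappa=W^t(\varphi)\in CH^m(X)$. By Proposition 2.2, it suffices to prove that
$$\deg(W(s)\cdot\varphi)=\deg(s\cdot\kappa)$$
is even.

By (H), we have $\kappa|_V=\pi^*\beta$ for some $\beta\in H^{2m}_G(B)$. The class of $\kappa$ is $\omega$-torsion by Proposition 1.1(c), so it restricts to zero on $V(\mathbb R)$. By (2.2), the map $V(\mathbb R)\to B(\mathbb R)$ has a continuous section. Hence $\beta$ restricts to zero on $B(\mathbb R)$, and is $\omega$-torsion. But $H^*_G(\mathbb P^m)$ is a free $\mathbb Z/2[\omega]$-module, so $\beta=0$.

The Gysin sequence now gives $\kappa=i_*\gamma$ in $H^{2m}(X)$, for some $\gamma\in H^{2m-2}(E)$. Thus, modulo $2$,
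$$\deg(s\cdot\kappa)=\int_{\{x\}\times B}\gamma\cup c_1(\mathcal N_E).$$
By (2.1), $\mathcal N_E$ restricts to $\mathcal O(-e)$ on $\{x\}\times B$. Since $e$ is even, the integral vanishes. ∎

**Theorem 2.6.** *In Situation 2.1, assume $N\ge m+2$. The following are equivalent:*

1. *$f$ is a sum of $N$ squares;*
2. *$X$ is rational over $\mathbb R$;*
3. *$X$ is stably rational over $\mathbb R$;*
4. *$X$ is retract rational over $\mathbb R$;*
5. *$X$ is $CH_0$-trivial.*

*Proof.* If (1) holds, the smooth quadric $X_K$ has a $K$-point, which gives (2). The implications from (2) to (5) hold for every smooth projective variety. Lemma 2.4 and Proposition 2.5 show that (5) implies (1). ∎

**Remark 2.7.** By Pfister's theorem, condition (1) always holds when $N\ge2^m$. For smaller $N$, Theorem 2.6 identifies stable rationality with the quantitative form of Hilbert's seventeenth problem, without deciding either. The first such case is $m=3$, $N=5$.

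The proof needs $4\mid\deg f$. If $e$ is odd, then $E^m$ is an $\omega$-torsion class with odd degree on $s$.

## 3. Stably irrational real varieties that deform to rational ones

### 3.1. Typical fibres

Let $U$ be a nonempty open subset of an affine space over $\mathbb Q$, and let $\mathcal X\to U$ be smooth and projective. Call a point $b\in U(\mathbb R)$, or its fibre $X$, *typical* if the rational cohomology class of every algebraic cycle on $X_{\mathbb C}$ or on $(X\times X)_{\mathbb C}$ has finite orbit under $\pi_1(U(\mathbb C),b)$. The next lemma follows an argument of Terasoma [Te] and Serre.

**Lemma 3.1.** *A point with algebraically independent coordinates is typical. The typical points of $U(\mathbb Q)$ are dense in $U(\mathbb R)$.*

*Proof.* Let $\Pi$ be the image of $\pi_1^{\text{ét}}(U,b)$ acting on the sum of the groups $H^{2c}(X^j_{\mathbb C},\mathbb Q_2(c))$, for $c\ge0$ and $j=1,2$. It is a compact $2$-adic Lie group containing the topological monodromy group.

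Put $F=\mathbb Q(b)$. Every cycle class comes from a cycle over a finite extension of $F$. So $b$ is typical as soon as $\operatorname{Gal}(\overline F/F)\to\Pi$ is surjective. This holds if $F$ is the function field of $U$. It also holds for all $b\in U(\mathbb Q)$ outside a thin set [Se, §10.6], and the complement of a thin set is dense for the real topology. ∎

### 3.2. The case $N=m+1$

Here $m=2^r$ and $n=2m$. We apply §3.1 to the family of all $X_f$, over the space $U$ of forms of degree $2e$ with smooth zero locus.

**Lemma 3.2.** *If $(m,2e)\neq(2,4)$ and $f$ is typical, then (H) holds.*

*Proof.* By Lemma 2.3, $H^{2m}(C_{\mathbb Q})$ is the anti-invariant part $T=H^m(S(\mathbb C),\mathbb Q)^-$. The map $H^{2m}(X(\mathbb C),\mathbb Q)\to T$ commutes with monodromy. By Lemma 2.4, it suffices to show that the subspace $T_0\subset T$ of vectors with finite orbit is zero.

By the theorem of the fixed part, $T_0$ is a constant subvariation of Hodge structure over a finite étale cover of $U$. Let $J$ be the Jacobian ring of $f$. Its socle has degree $\nu=2(m+1)(e-1)$. By Griffiths and Steenbrink [St], [CaT],
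$$T^{m-q,q}\simeq J_{a(q)},\qquad a(q)=e(2q+1)-m-1,$$
and the infinitesimal variation of Hodge structure is, up to nonzero constants, multiplication by $J_{2e}$. So $J_{2e}$ kills $T_0^{m-q,q}$.

For $q\le m/2$ we have $a(q)\le\nu/2$. Our assumptions give $2e\le\nu/2$, so $a(q)+2e\le\nu$. By Macaulay duality, $J_{2e}$ kills no nonzero element of $J_{a(q)}$. Thus $T_0^{m-q,q}=0$ for $q\le m/2$, and $T_0=0$ by Hodge symmetry. ∎

**Theorem 3.3.** *In Situation 2.1, assume that $N=m+1$, that $(m,2e)\neq(2,4)$, and that $f$ is typical. Then $X$ is not $CH_0$-trivial. In particular it is neither stably rational nor retract rational over $\mathbb R$.*

*Proof.* By Lemma 3.2 and Proposition 2.5, it suffices to show that $f$ is not a sum of $N$ squares. Suppose it is. The closure of a rational section of $\pi$ then gives $\xi\in CH^m(X)$ with $\deg(\xi\cdot\varphi)=1$. By (H), we can write
$$\xi=\pi^*\beta+i_*\gamma\quad\text{in }H^{2m}_G(X),\qquad\gamma\in H_G^{2m-2}(E).$$
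Restrict this to the fibre over a real point of $B$, and pass to ordinary cohomology. The term $\pi^*\beta$ contributes zero. The fibre meets $E$ transversally in $Q$, which has dimension $m-1$. By (E3), $\gamma|_Q$ has zero image in $H^{2m-2}(Q)$. So $\deg(\xi\cdot\varphi)$ is even, a contradiction. ∎

Together with Lemma 3.1, this proves Theorem B.

**Corollary 3.4.** *Keep the numerical assumptions of Theorem 3.3. The set $\Omega$ of smooth positive forms of degree $2e$ is connected. The forms for which $X_f$ is not stably rational are dense in $\Omega$. The set of forms for which $X_f$ is rational is nonempty, and it is dense if $m=2$.*

*Proof.* Positive forms make up an open convex cone. A singular positive form is singular at a pair of conjugate nonreal points. Such a pair depends on $2m$ real parameters and imposes $2(m+1)$ independent real conditions. The singular forms thus have codimension at least $2$ in the cone, and $\Omega$ is connected.

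The second assertion follows from Lemma 3.1 and Theorem 3.3. The form $\sum_{j=0}^m x_j^{2e}$ lies in $\Omega$ and is a sum of $N$ squares, so it gives a rational variety. For $m=2$, sums of three squares are dense among nonnegative forms by Benoist's theorem [Be]. ∎

Taking products with projective spaces, we see that in every dimension $n\ge4$, none of rationality, stable rationality and $CH_0$-triviality is a deformation invariant of smooth projective geometrically rational real varieties.

## 4. Fano varieties of Picard rank one

**Situation 4.1.** Let $\iota\colon X\to P$ be a smooth real divisor of dimension $n$, of one of the following two kinds.

(a) $P\subset\mathbb P^8$ is the smooth hyperplane section of $\operatorname{Gr}(2,5)$ defined by $e_1^*\wedge e_2^*+e_3^*\wedge e_4^*$, and $X$ is cut out by a quadric. Here $n=4$, and $X$ is a Gushel–Mukai fourfold.

(b) $n\ge4$ is a power of $2$, $P$ is the quadric $x_1^2+\dots+x_{n+2}^2=x_0^2$, and $X$ is cut out by a cubic.

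The word "typical" refers to the family of all such divisors in $P$. Let $h$ be the hyperplane class, and put $d=n/2-1$.

By the Lefschetz theorem, the integral cohomology of $X(\mathbb C)$ is torsion free and vanishes in odd degrees. It has rank one in each even degree other than $n$, and $h^j$ generates it in degree $2j<n$. So a correspondence $W\in CH_n(X\times X)$ acts in degree $2j\neq n$ by an integer $a_j$.

### 4.1. The action of correspondences

The next proof uses the fact that correspondences act on the vanishing cohomology by scalars. This idea appears in Voisin's work on cubics [Vo].

**Lemma 4.2.** *If $X$ is typical, then every $W\in CH_n(X\times X)$ acts on $H^n(X)$ either nilpotently or invertibly.*

*Proof.* Let $H=H^n(X(\mathbb C),\mathbb Z)$. Let $A\subset H$ be the image of $H^n(P(\mathbb C),\mathbb Z)$, which is saturated by the Lefschetz theorem. Let $T=A^\perp$, so that $H_{\mathbb Q}=A_{\mathbb Q}\oplus T_{\mathbb Q}$.

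Monodromy acts trivially on $A$ and absolutely irreducibly on $T_{\mathbb Q}$. Its image is either finite or Zariski dense in $O(T_{\mathbb Q})$ [De, 4.4.1]. If it were finite, the form on $T$ would be definite. This is excluded by the Hodge–Riemann relations, because $T^{n/2,n/2}$ and $T^{n/2+1,n/2-1}$ are both nonzero; see [DIM] for (a) and [SGA7, XI] for (b).

Since $X$ is typical, $W$ commutes with a subgroup of finite index of the monodromy group, and hence with $SO(T_{\mathbb Q})$. So $W$ preserves $A$ and acts on $T$ by an integer $\mu$. Therefore $W-\mu$ kills $T$ and maps $H$ into $A$.

The cup product on $A$ takes only even values. In case (a) this holds because $[X]=2h$ in $P$. In case (b) it holds because $A=\mathbb Zh^{n/2}$ and $h^n=6$. As $H$ is unimodular and $A$ is saturated, $H\to A^\vee$ is surjective with kernel $T$. It follows that $A\subset T+2H$. Thus $(W-\mu)^2=0$ on $H/2$. ∎

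**Lemma 4.3.** *For every $W\in CH_n(X\times X)$ and $2\le j\le d$, one has $a_j\equiv a_{j+d}\pmod 2$.*

*Proof.* The statement is empty for $n=4$, so we are in case (b). We use Rost's decompositions of Chow motives of quadrics [Ro], [KM]. Splitting off a hyperbolic plane gives
$$M(\mathbb H\perp\psi)=\mathbb Z\oplus M(\psi)(1)\oplus\mathbb Z(\dim\psi).$$
If $\psi$ is an anisotropic Pfister neighbour with complementary form $\psi'$, and $2t=\dim\psi-\dim\psi'$, then
$$M(\psi)=\bigoplus_{l=0}^{t-1}R(l)\oplus M(\psi')(t).$$
Here the Rost motive $R$ depends only on the ambient Pfister form.

The form defining $P$ is $\mathbb H\perp(n+1)\langle1\rangle$. Apply the second formula to $(n+1)\langle1\rangle\subset2n\langle1\rangle$, and then to $(n-1)\langle1\rangle\subset n\langle1\rangle$. From now on let $R$ be the Rost motive of $n\langle1\rangle$. We find that $M(P)$ has direct summands $R(j)$ for $2\le j\le d+1$. The summand $R(j)$ carries the cohomology of $P$ in degrees $2j$ and $2(j+d)$. The same formula shows that $R$ is a summand of the motive of the anisotropic real quadric $Y$ of dimension $d$, carrying its cohomology in degrees $0$ and $2d$.

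For $0\le j\le n$ with $j\neq n/2$, the correspondence $\iota_*W\iota^*$ sends a generator of $H^{2j}(P(\mathbb C),\mathbb Z)$ to $\pm3a_j$ times a generator of $H^{2j+2}(P(\mathbb C),\mathbb Z)$. For $2\le j\le d$, its component between the summands $R(j)$ and $R(j+1)$ is an endomorphism of $R$. This gives a cycle $\Gamma\in CH_d(Y\times Y)$ whose degrees over the two factors are $\pm3a_j$ and $\pm3a_{j+d}$. By (2.3), both are congruent to $\eta(\Gamma)$ modulo $2$. ∎

### 4.2. The obstruction

**Theorem 4.4.** *In Situation 4.1, assume that $X$ is typical, that $\mathcal O(1)$ is trivial on $X(\mathbb R)$, and that $\dim H^*(X(\mathbb R),\mathbb Z/2)\ge4$. Then $X$ is not $CH_0$-trivial.*

*Proof.* Suppose it is, and take $W$ as in Proposition 1.1. We work in the bounded derived category of finitely generated $\mathbb Z_2[G]$-modules. Put $\mathcal K=R\Gamma(X(\mathbb C),\mathbb Z_2)$.

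The endomorphism $u=\sum n_jp_{j*}q_j^*$ of $\mathcal K$ factors through $\bigoplus R\Gamma(Z_j(\mathbb C),\mathbb Z_2)$. This last complex is perfect, because $G$ acts freely on each $Z_j(\mathbb C)$. The algebra $\operatorname{End}(\mathcal K)$ is finite over $\mathbb Z_2$, so $\epsilon=\lim u^{k!}$ exists and is an idempotent of $u\mathbb Z_2[u]$. It gives a splitting
$$\mathcal K=\mathcal K'\oplus\mathcal K'',\qquad\mathcal K'=\epsilon\mathcal K .$$
The complex $\mathcal K'$ is a direct summand of a perfect complex, so it is perfect.

Each group $H^{2j}(X(\mathbb C),\mathbb Z_2)$ belongs entirely to $\mathcal K'$ or entirely to $\mathcal K''$. This is clear when $2j\ne n$, and follows from Lemma 4.2 when $2j=n$. Let $I$ be the set of $j$ for which it belongs to $\mathcal K'$. Then:

- $1\in I$, by Proposition 1.1(b);
- $0\notin I$, because no $p_j$ is dominant;
- $n\notin I$, because $X$ has real points and $Z_j$ has none, so each $q_j$ has even degree;
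- for $2\le j\le d$, one has $j\in I$ if and only if $j+d\in I$, by Lemma 4.3.

The only indices not covered by this list are $n/2$ and $n-1$.

*Suppose that $n/2\notin I$.* For $2j\neq n$, the involution $\sigma$ acts on $H^{2j}(X(\mathbb C),\mathbb Q_2)$ by $(-1)^j$. Its Lefschetz number on $\mathcal K'$ is therefore $\sum_{j\in I}(-1)^j$. The pairs $\{j,j+d\}$ cancel because $d$ is odd, so this number is $-1$ or $-2$. But finitely generated projective $\mathbb Z_2[G]$-modules are free, so $\sigma$ has Lefschetz number zero on a perfect complex. This is a contradiction.

*Suppose that $n/2\in I$.* Let $c$ be the number of $j\in[2,d]$ that are not in $I$. Put $\mathcal F=\mathcal K''\otimes^L\mathbb Z/2$. Then $\dim H^*(\mathcal F)\le2c+3$.

The finitely generated graded $\mathbb Z/2[\omega]$-module $M=H^*(G,\mathcal F)$ is a direct summand of $H^*_G(X)$. Its complement is $\omega$-torsion, since $\mathcal K'$ is perfect. By (E2), $M$ has rank $\rho=\dim H^*(X(\mathbb R),\mathbb Z/2)$. Write $M$ as the sum of a free module and $t$ cyclic torsion modules. The long exact sequence of (E1), applied to $\mathcal F$, gives
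$$\dim H^*(\mathcal F)=\dim\operatorname{coker}(\omega)+\dim\ker(\omega)=\rho+2t .$$

The class $h\in H^2_G(X)$ restricts to zero on $X(\mathbb R)$, where $\mathcal O(1)$ has a nowhere vanishing real section. So the $c$ classes $(1-\epsilon)h^j$, for $j\in[2,d]\setminus I$, are $\omega$-torsion elements of $M$. Their images in $H^*(\mathcal F)$ are linearly independent, so they are independent modulo $\omega M$. Hence $t\ge c$ and $\rho\le3$, contrary to the assumption. ∎

### 4.3. The examples

**Theorem 4.5.** *In each case of Situation 4.1, there is a nonempty open set of smooth real divisors $X$ with connected real locus, whose typical members are not $CH_0$-trivial over $\mathbb R$. Such members can be chosen to be defined over $\mathbb Q$.*

*Proof.* It suffices to find one real equation that cuts $P(\mathbb R)$ transversally along an $S^{n-1}$-bundle over a circle, on which $\mathcal O(1)$ is trivial. Such a manifold is connected and has total Betti number $4$ modulo $2$. These properties persist under small changes of the equation, so Lemma 3.1 and Theorem 4.4 then apply.

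In case (b), take $x_0(2x_1^2+2x_2^2-x_0^2)$. The coordinate $x_0$ does not vanish on the sphere $P(\mathbb R)$, and the equation cuts out $S^1\times S^{n-1}$ transversally.

In case (a), let $V_4=\langle e_1,\dots,e_4\rangle$. The scheme $P\cap\mathbb P(\Lambda^2V_4)$ is a smooth split quadric threefold. So some real plane meets $P$, as a scheme, in a smooth conic $\Gamma$ with real points. Let $\ell_1,\dots,\ell_6$ be linear equations of this plane in $\mathbb P^8$, and let $q_0$ be a positive definite quadratic form.

The function $\sum\ell_j^2/q_0$ on $P(\mathbb R)$ vanishes exactly on the circle $\Gamma(\mathbb R)$, and its Hessian is positive definite in the normal directions. For small $\varepsilon>0$, the quadric $\sum\ell_j^2=\varepsilon q_0$ thus cuts out transversally the boundary of a tubular neighbourhood of $\Gamma(\mathbb R)$. The bundle $\mathcal O(1)$ has degree $2$ on $\Gamma$. It is therefore trivial on $\Gamma(\mathbb R)$, and hence on the closed neighbourhood. ∎

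## 5. Unramified cohomology of the fourfolds $x^2+y^2+z^2=f$

**Proposition 5.1.** *In Situation 2.1, let $m=2$ and $N=3$. Then $H^3(X(\mathbb C),\mathbb Z)=0$, and*
$$H^j(\mathbb R,\mathbb Z/2)\to H^j_{\mathrm{nr}}(\mathbb R(X)/\mathbb R,\mathbb Z/2)$$
*is an isomorphism for every $j$.*

*Proof.* Lemma 2.3 and the Gysin sequence of $E$ show that $H^3(X(\mathbb C),\mathbb Z)=0$. They also show that $\operatorname{Pic}(X_{\mathbb C})$ is freely generated by $E$ and $\pi^*\mathcal O(1)$, so $H^1(G,\operatorname{Pic}(X_{\mathbb C}))=0$.

The maps in the statement are injective because $X(\mathbb R)\ne\emptyset$. For $j\le2$, surjectivity follows from the rationality of $X_{\mathbb C}$ and the vanishing just noted. For $j\ge5$, it follows from the connectedness of $X(\mathbb R)$, by [CPa].

Let $j\in\{3,4\}$, and let $\alpha$ be an unramified class of degree $j$. For the quadric surface $X_K$, the map
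$$H^j(K,\mathbb Q/\mathbb Z(j-1))\to H^j_{\mathrm{nr}}(K(X_K)/K,\mathbb Q/\mathbb Z(j-1))$$
is surjective, by results of Kahn, Rost and Sujatha [KRS], [KS] recalled in [CPS, §6]. Its source is killed by $2$, since $K(\sqrt{-1})$ has cohomological dimension $2$. By the norm residue theorem, $H^j(-,\mathbb Z/2)$ is the $2$-torsion subgroup of $H^j(-,\mathbb Q/\mathbb Z(j-1))$ for both fields. So $\alpha$ comes from a class $\beta\in H^j(K,\mathbb Z/2)$.

After subtracting a constant class, we may assume that $\alpha$ vanishes at one real point. It then vanishes at all of them, because $X(\mathbb R)$ is connected. By (2.2), $\beta$ vanishes at every real point of a dense open subset of $B$, and hence over every real closure of $K$. In degrees $j>\dim B$ this forces $\beta=0$ [CPa]. ∎
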